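# The sharp transversal variation condition for the Dirichlet and regularity problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=-\operatorname{div}A\nabla$ be a real, possibly non-symmetric, elliptic operator on $\mathbb R^{n+1}_+$. Let $N(\varepsilon)$ count, in a Carleson sense, the jumps of $A$ of size $\varepsilon$ in the transversal variable $t$. We prove that the $L^p$ Dirichlet and regularity problems are solvable for suitable $p$ if $\int_0^1\sqrt{N(\varepsilon)}\,d\varepsilon<\infty$, and that this condition is sharp. In particular, an $L^1$ Carleson condition on $\partial_tA$ suffices in every dimension, while the $L^2$ condition does not. The coefficients may also depend on a Dahlberg–Kenig–Pipher function, so the theorem contains both the $t$-independent and the DKP classes.

## 1. Introduction

Let $\Omega=\{(x,t):x\in\mathbb R^n,\ t>0\}$, $n\ge1$. A real measurable matrix $A$ is *$\lambda$-elliptic* if $A\xi\cdot\xi\ge\lambda|\xi|^2$ and $|A|\le\lambda^{-1}$. Put $L=-\operatorname{div}A\nabla$ and $L^*=-\operatorname{div}A^T\nabla$.

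Let $\mathcal N$ be the nontangential maximal function and $\widetilde{\mathcal N}_r$ its version with $L^r$ Whitney averages. For $f\in C_c^\infty(\mathbb R^n)$, let $u$ be the finite-energy solution of $Lu=0$ with trace $f$. Solvability of the Dirichlet and regularity problems means
$$(D)_p:\ \|\mathcal Nu\|_p\lesssim\|f\|_p,\qquad (R)_p:\ \|\widetilde{\mathcal N}_2(\nabla u)\|_p\lesssim\|\nabla f\|_p .$$
The estimate $(D)_p$ holds for some $p<\infty$ exactly when the elliptic measure belongs to $A_\infty$.

### Known results

Elliptic measure can be singular [CFK, MM]. Both problems are solvable, for suitable exponents, in two classical cases and for their Carleson perturbations [FKP, KP2].

* **$t$-independent coefficients.** After [JK, KKoPT], the general case is due to Hofmann, Kenig, Mayboroda and Pipher [HKMP]. See [PPU] for an extension to antisymmetric parts in BMO.
* **DKP coefficients**, whose full gradient satisfies an $L^2$ Carleson condition. See [KP3] for the Dirichlet problem and [DHP, MPT, Fe] for regularity.

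The best results I know that assume only a condition on $\partial_tA$ are Ulmer's [U1, U2]. He solves both problems when $t|\partial_tA|\le C$ and $\int_0^\infty\|\partial_tA(\cdot,t)\|_\infty dt<\infty$. For $n=1$ he solves the Dirichlet problem under the case $q=1$ of the condition
$$\Big(t\sup_{B((x,t),t/2)}|\partial_tA|\Big)^q\,\frac{dx\,dt}{t}\quad\text{is a Carleson measure.}\tag{$C_q$}$$

These results leave three questions open. Does $(C_1)$ suffice in every dimension? Does $(C_2)$, the transversal part of the DKP condition, suffice? Can $t$-independent and DKP coefficients be combined? We show that the answers are yes, no and yes.

### New results

For a dyadic cube $Q\subset\mathbb R^n$ put $I_Q=(\ell(Q)/4,2\ell(Q))$ and $U_Q=3Q\times I_Q$. Inclusions of cubes allow equality. Numbers $c_Q\ge0$ are *Carleson* if $\sum_{Q\subset R}c_Q|Q|\le C|R|$ for every dyadic $R$. A bounded function $P:\Omega\to\mathbb R^k$ is *DKP* if $(\operatorname{osc}_{U_Q}P)^2$ is Carleson.

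Let $b:\Omega\to\mathbb R^d$ be bounded and Borel. A family $\mathcal F$ of dyadic subcubes of $R$ is an *$\varepsilon$-cut* if
$$\|b(\cdot,t)-b(\cdot,s)\|_{L^\infty(3Q)}\le\varepsilon\qquad(t\in I_Q,\ s\in I_{Q'})$$
whenever $Q\subset Q'\subset R$ and no cube $S$ with $Q\subset S\subset Q'$ belongs to $\mathcal F$. Define
$$N_b(\varepsilon)=\sup_R\ \inf_{\mathcal F\ \varepsilon\text{-cut in }R}\ \frac1{|R|}\sum_{Q\in\mathcal F}|Q| .$$
This involves no regularity in $x$, and $N_b=0$ if $b$ is independent of $t$.

**Theorem 1.** *Let $A=\Psi(b,P)$ be elliptic, where $\Psi$ is a smooth matrix-valued function on $\mathbb R^d\times\mathbb R^k$, $P$ is DKP, and*
$$\int_0^1\sqrt{N_b(\varepsilon)}\,d\varepsilon<\infty .\tag{J}$$
*Then the elliptic measures of $L$ and $L^*$ belong to $A_\infty$. For $1<p<\infty$, $(R)_p$ holds for $L$ if and only if $(D)_{p'}$ holds for $L^*$. In particular, $(R)_p$ holds for some $p>1$.*

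Let $J_b(\varepsilon)$ be the supremum of the number of non-overlapping intervals $[s,t]$ with $\|b(\cdot,t)-b(\cdot,s)\|_\infty>\varepsilon$. We say that $b$ has *finite $q$-variation* if $\sum_i\|b(\cdot,t_{i+1})-b(\cdot,t_i)\|_\infty^q$ is bounded over all increasing sequences $(t_i)$.

**Corollary 2.** *For every $n\ge1$, the conclusions of Theorem 1 hold for an elliptic $A$ in each of the following cases.*

1. *$A$ satisfies $(C_1)$.*
2. *$A$ has finite $q$-variation for some $q<2$.*
3. *$A$ is a finite sum $\sum_iP_i(x,t)B_i(x)$, with $P_i$ DKP and $B_i\in L^\infty(\mathbb R^n)$.*

Case 3 includes $B(x)+C(x)\sin\log\log(e+1/t)$ with merely measurable matrices $B$ and $C$.

**Theorem 3 (sharpness).** *Let $\nu:(0,1]\to[1,\infty)$ satisfy $\int_0^1\sqrt\nu\,d\varepsilon=\infty$, with $\varepsilon^\gamma\nu(\varepsilon)$ nonincreasing for some $\gamma>1$. For every $n\ge1$ and $0<\delta\le1/8$ there is a symmetric $A\in C^\infty(\Omega)$ with $|A-I|\le2\delta$ such that:*

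1. *$N_A(\varepsilon)+J_A(\varepsilon)\le C\nu(\varepsilon)$ for $0<\varepsilon\le1$;*
2. *$A$ satisfies $(C_q)$ for every $q>1$;*
3. *the elliptic measure is singular with respect to Lebesgue measure.*

The choice $\nu(\varepsilon)=16\,\varepsilon^{-2}(4+\log\frac1\varepsilon)^{-2}$, $\gamma=3/2$, gives $\int_0^\infty\varepsilon J_A(\varepsilon)\,d\varepsilon<\infty$. This $A$ has finite $2$-variation. So the exponents in cases 1 and 2 of Corollary 2 are both optimal.

### Method

The key idea is taken from Fackler's work on non-autonomous maximal regularity [Fa]. The Kato estimate is uniform on a complex neighbourhood of the elliptic matrices. Cauchy's inequalities therefore make it Lipschitz in the coefficients, and one can telescope over jumps.

We apply this to the Carleson measures generated by homogenization correctors. Jumps of the same size act on disjoint families of Whitney boxes, so their costs add in squares. Chaining over the sizes, as in Dudley's entropy bound, then gives (J). The bounds on higher derivatives give the dependence on $P$.

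The use of the Kato estimate to correct the function $t$ goes back to [HKMP]. Homogenization was used to obtain $A_\infty$ beyond the DKP class in [DGQM].

## 2. Tools and proof of Corollary 2

Write $\|F\|_U=(|U|^{-1}\int_U|F|^2)^{1/2}$. Write $F\in CM$ if $|F|^2dx\,dt/t$ is a Carleson measure, and put
$$\mathcal AF(x)=\Big(\iint_{|y-x|<t}|F|^2\,\frac{dy\,dt}{t^{n+1}}\Big)^{1/2}.$$
Let $\dot W_0^{1,2}$ be the space of finite-energy functions on $\Omega$ with zero trace. We use the following known results.

**(T1)** [AHMT, AKM] Let $\mathcal L=-\operatorname{div}\mathbb B\nabla$ be a system on $\mathbb R^n$ with bounded, pointwise uniformly accretive complex coefficients. Then $\theta_s=s(1+s^2\mathcal L)^{-1}\operatorname{div}$ satisfies the Kato and off-diagonal estimates
$$\int_0^\infty\|\theta_s\mathbf f\|_2^2\frac{ds}s\le C\|\mathbf f\|_2^2,\qquad\|1_E\theta_s1_F\|_{2\to2}\le Ce^{-c\operatorname{dist}(E,F)/s}.$$
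The constants depend only on the dimensions and the ellipticity bounds.

**(T2)** [KKiPT] If $t\nabla u\in CM$ uniformly for all solutions with $|u|\le1$, then the elliptic measure belongs to $A_\infty$.

**(T3)** [KP2, DFM] If $(D)_{p'}$ holds for $L^*$, then every $y\in\dot W_0^{1,2}$ satisfies
$$\|\widetilde{\mathcal N}_1(\nabla y)\|_p\lesssim\sup\Big\{\Big|\int_\Omega A\nabla y\cdot\nabla z\Big|:\ z\in\dot W^{1,2}_0,\ \|\mathcal A(t\nabla z)\|_{p'}\le1\Big\}.$$
This is the theorem in [Fe, §2.1] applied to $\mathbf F=\nabla y$. Also, $(R)_p$ for $L$ always implies $(D)_{p'}$ for $L^*$ [KP1].

**(T4)** [CMS; Fe, §2.2] For $\mu\in CM$,
$$\int_\Omega|FG|\frac{dx\,dt}t\lesssim\int_{\mathbb R^n}\mathcal AF\,\mathcal AG,\qquad\int_\Omega|\mu FG|\frac{dx\,dt}t\lesssim\int_{\mathbb R^n}\mathcal NF\,\mathcal AG .$$

**Lemma 4.** *(a) If $\alpha_Q=\sup_{s,t\in I_Q}\|b(\cdot,t)-b(\cdot,s)\|_{L^\infty(3Q)}$ is Carleson, then $N_b(\varepsilon)\lesssim1/\varepsilon$. (b) Always $N_b\le3J_b$.*

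*Proof.* (a) Fix $R$ and put $s_Q=\sum_{Q\subset S\subset R}\alpha_S$. For $\tau\in[0,\varepsilon)$ let $\mathcal F_\tau$ consist of the cubes $Q$ for which $(s_Q-\alpha_Q,s_Q]$ meets $\tau+\varepsilon\mathbb Z$. Along a chain avoiding $\mathcal F_\tau$ we have $\sum\alpha_S\le\varepsilon$. Consecutive intervals $I_S$ overlap, so $\mathcal F_\tau$ is an $\varepsilon$-cut. The average over $\tau$ of $\sum_{\mathcal F_\tau}|Q|$ is at most $\varepsilon^{-1}\sum_{Q\subset R}\alpha_Q|Q|$.

(b) Go down through the generations of $R$. Select a whole generation if there is a jump larger than $\varepsilon$ in $L^\infty(\mathbb R^n)$ between a height in its interval $I_Q$ and a height in the interval of some generation visited since the last selection, itself included. The selected cubes form an $\varepsilon$-cut. The jumps attached to every third selection lie in disjoint intervals, so at most $3J_b(\varepsilon)$ generations are selected. ∎

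Corollary 2 now follows from Theorem 1. In cases 1 and 2 take $b=A$; then $N_b\lesssim\varepsilon^{-1}$ and $N_b\lesssim\varepsilon^{-q}$ respectively. In case 3 take $b=(B_i)$ and $P=(P_i)$.

## 3. A homogenized DKP condition

For a matrix field $\sigma$ put $(\operatorname{div}\sigma)_k=\sum_i\partial_i\sigma_{ki}$. If $\sigma$ is antisymmetric, then $\operatorname{div}\sigma$ is divergence free. For each basis vector $e=e_j$ of $\mathbb R^{n+1}$, consider decompositions
$$A(e+\nabla w)=\bar a+\operatorname{div}\sigma+E\quad\text{in }U_Q,\tag{1}$$
where $w,\sigma\in W^{1,2}(U_Q)$, $\sigma$ is antisymmetric, and $\bar a$ is a constant vector. The *cost* of (1) is
$$\ell(Q)^{-1}\big(\|w\|_{U_Q}+\|\sigma\|_{U_Q}\big)+\|E\|_{U_Q}.$$
Let $h_Q(A)$ be the sum over $j$ of the infimal costs.

**Theorem 5.** *Suppose that $h_Q(A)^2$ is Carleson. Then the elliptic measure of $L^*$ belongs to $A_\infty$, and $(D)_{p'}$ for $L^*$ implies $(R)_p$ for $L$.*

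The choice $w=\sigma=0$ gives the weak DKP class treated in [Fe].

### 3.1 Global correctors

**Lemma 6.** *If $h_Q(A)^2$ is Carleson, there are $w_j\in W^{1,2}_{\rm loc}(\Omega)$, antisymmetric $\sigma_j\in W^{1,2}_{\rm loc}(\Omega)$, fields $E_j$ and a smooth matrix $\bar A$ such that*
$$A(e_j+\nabla w_j)=\bar Ae_j+\operatorname{div}\sigma_j+E_j\quad\text{in }\Omega\qquad(1\le j\le n+1).\tag{2}$$
*Moreover:*

* *$|w_j|\le t/2$, and the $L^2$ Whitney averages of $\nabla w_j$ are bounded;*
* *$|\bar A|+t|\nabla\bar A|\lesssim1$ and $\bar d:=\bar A_{n+1,n+1}\ge\lambda/2$;*
* *$\mu:=t|\nabla\bar A|+\sum_j(|\sigma_j|/t+|E_j|)\in CM$.*

*Proof.* Fix $e=e_j$. Choose $\eta_Q>h_Q(A)$ with $\eta_Q^2$ Carleson; in particular $\eta_Q\lesssim1$. For each $Q$ choose a decomposition (1) of cost at most $\eta_Q$. Write $\ell=\ell(Q)$ and $V_Q=2Q\times(\ell/3,3\ell/2)$.

*Step 1: the constants $\bar a$.* The field $F=A(e+\nabla w)$ satisfies
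$$\operatorname{div}F=\operatorname{div}E.\tag{3}$$
Let $B$ be a ball of radius comparable to $\ell$ with $2B\subset U_Q$. Caccioppoli's inequality gives $\|\nabla w\|_B+\|\nabla w\|_{V_Q}\lesssim1$. If $\zeta\ge0$ is a standard bump function on $B$ with integral one, then (1) gives
$$\bar a=\int\zeta F+O(\eta_Q).\tag{4}$$
Thus $|\bar a|\lesssim1$. Testing (3) with $\zeta w$ gives $\int\zeta F\cdot\nabla w=O(\eta_Q)$. Also $\int\zeta\nabla w=O(\eta_Q)$. Hence
$$\bar a\cdot e\ge\lambda\int\zeta|e+\nabla w|^2-C\eta_Q\ge\lambda-C'\eta_Q .$$
If $C'\eta_Q>\lambda/2$, replace the decomposition by $w=\sigma=0$, $\bar a=e$, $E=Ae-e$. Now every cube has cost $\lesssim\eta_Q$ and $\bar a\cdot e\ge\lambda/2$.

*Step 2: neighbouring cubes.* If $V_Q\cap V_S\neq\emptyset$, choose $B$ as above with $2B\subset U_Q\cap U_S$. Subtracting the two equations (3) and using Caccioppoli's inequality gives $\|\nabla(w^Q-w^S)\|_B\lesssim\eta_Q+\eta_S$. By (4),
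$$|\bar a^Q-\bar a^S|\lesssim\eta_Q+\eta_S.\tag{5}$$

*Step 3: truncation.* Let $\tilde w$ be $w$ truncated at $\pm\ell/6$. Put $y=w-\tilde w$ and $D=\{|w|>\ell/6\}$. Then $\nabla y=1_D\nabla w$ and $|D|\lesssim\eta_Q^2|U_Q|$. Test (3) with $\chi^2y$, where $\chi$ is a cutoff in $U_Q$ equal to one on $V_Q$:
$$\int A\nabla y\cdot\nabla(\chi^2y)=\int(E-1_DAe)\cdot\nabla(\chi^2y).$$
It follows that $\|\nabla y\|_{V_Q}\lesssim\eta_Q$. On $V_Q$ we may therefore replace $(w,E)$ by $(\tilde w,E-A\nabla y)$. All bounds persist there, and now $|w|\le t/2$.

*Step 4: gluing.* Take a nonnegative partition of unity $\chi_Q\in C_c^\infty(V_Q)$ with $|\nabla\chi_Q|\lesssim1/\ell(Q)$. Set
$$(w_j,\sigma_j,\bar Ae_j)=\sum_Q\chi_Q\,(w^Q,\sigma^Q,\bar a^Q),\qquad E_j=\sum_Q\big(\chi_QE^Q+w^QA\nabla\chi_Q-\sigma^Q\nabla\chi_Q\big).$$
Then (2) holds. By (5) and $\sum\nabla\chi_Q=0$, we have $\|\mu\|_{V_Q}\lesssim\sum_{S:V_S\cap V_Q\ne\emptyset}\eta_S$. So $\mu\in CM$. The other bounds follow directly. ∎

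We also need one identity. For smooth $Y:\Omega\to\mathbb R^n$, put $\mathcal RY=(-t\partial_tY,\ t\operatorname{div}_xY)$. Then
$$(Y,0)-\mathcal RY=\big(\partial_t(tY),-\operatorname{div}_x(tY)\big)\quad\text{is divergence free.}\tag{6}$$

### 3.2 The Dirichlet problem

Let $L^*u=0$ and $|u|\le1$. Fix a cube $R$ of side $r$, and let $0<\tau<r$. Choose a cutoff $\psi\in C_c^\infty(2R\times(\tau/2,2r))$ with $0\le\psi\le1$ and $\psi=1$ on $R\times(\tau,r)$, such that $t|\nabla\psi|\lesssim1$ and $\int|\nabla\psi|\lesssim|R|$.

Use (2) with $j=n+1$ and drop the index. Put
$$G=t+w\in[t/2,3t/2],\qquad m=\psi^2/\bar d,\qquad X^2=\int t\psi^2|\nabla u|^2<\infty.$$
The division by $\bar d$ follows [KP3]. Testing the equation with $uGm$ gives
$$\int Gm\,A\nabla u\cdot\nabla u=-\int uG\,A\nabla m\cdot\nabla u-\frac12\int m\,A\nabla G\cdot\nabla(u^2).\tag{7}$$
The left side is $\gtrsim X^2$.

Write $m\bar Ae=(Y,\psi^2)$, and note that $m\operatorname{div}\sigma=\operatorname{div}(m\sigma)-\sigma\nabla m$. By (2) and (6), $mA\nabla G$ differs from
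$$\psi^2e+\mathcal RY-\sigma\nabla m+mE$$
by a compactly supported divergence-free $L^2$ field. That field contributes nothing to (7). The term $\psi^2e$ contributes at most $\int|\partial_t\psi^2|\lesssim|R|$.

For the other terms, $t|\nabla m|+t|\nabla Y|\lesssim\psi\,(t|\nabla\psi|+t|\nabla\bar A|)\lesssim\psi$. Hence
$$|GA\nabla m|+|\mathcal RY|+|\sigma\nabla m|+|mE|\lesssim\psi\rho,\qquad\rho:=t|\nabla\psi|+\mu1_{\operatorname{supp}\psi}.$$
Since $\int\rho^2\,dx\,dt/t\lesssim|R|$, we obtain $X^2\lesssim|R|+X|R|^{1/2}$. So $X^2\lesssim|R|$. Let $\tau\to0$ and apply (T2).

### 3.3 The regularity problem

Assume $(D)_{p'}$ for $L^*$. Let $u$ solve $Lu=0$ with data $f\in C_c^\infty(\mathbb R^n)$. Take an even $\varphi\in C_c^\infty(\mathbb R^n)$ with integral one, and set
$$f_t=\varphi_t*f,\qquad g=\nabla_xf_t,\qquad\Theta=|\partial_tf_t|+t|\nabla g|.$$
Both $\partial_tf_t$ and $t\nabla g$ are convolutions of $\nabla f$ with dilates of test functions of mean zero. The Littlewood–Paley and maximal inequalities give
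$$\|\mathcal A\Theta\|_p+\|\mathcal N(|g|+\Theta)\|_p\lesssim\|\nabla f\|_p.\tag{8}$$

Define $\xi=(g,\xi_{n+1})$ by $\xi_{n+1}=-\bar d^{-1}\sum_{j\le n}\bar A_{n+1,j}\,g_j$. Then $\bar A\xi=(Y,0)$ for a smooth $Y$, and
$$|\xi|\lesssim|g|,\qquad t|\nabla\xi|+t|\nabla Y|\lesssim\Theta+t|\nabla\bar A||g| .$$
Our approximate solution is the two-scale expansion
$$v=f_t+t\xi_{n+1}+\sum_jw_j\xi_j .$$
Its gradient is
$$\nabla v=\sum_j\xi_j(e_j+\nabla w_j)+\mathbf r,\qquad\mathbf r=(\partial_tf_t)e_{n+1}+t\nabla\xi_{n+1}+\sum_jw_j\nabla\xi_j .$$
Lemma 6 and (8) give $\|\widetilde{\mathcal N}_2(\nabla v)\|_p\lesssim\|\nabla f\|_p$. By (2) and (6), $\operatorname{div}A\nabla v=\operatorname{div}\mathcal E$, where
$$\mathcal E=\mathcal RY+\sum_j(\xi_jE_j-\sigma_j\nabla\xi_j)+A\mathbf r,\qquad|\mathcal E|\lesssim\Theta+\mu\,(|g|+\Theta).$$

We have $|g|+\Theta\le C_f(1+t)^{-n-1}1_{\{|x|\le C_f(1+t)\}}$, and the Whitney averages of $\mu$ and $\nabla w_j$ are bounded. So $\nabla v,\mathcal E\in L^2(\Omega)$. Since $|v-f_t|\le C_ft$, the trace of $v$ is $f$. Thus $u-v\in\dot W_0^{1,2}$.

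For $z\in\dot W_0^{1,2}$, density of test functions, (T4) and (8) give
$$\Big|\int A\nabla(u-v)\cdot\nabla z\Big|=\Big|\int\mathcal E\cdot\nabla z\Big|\lesssim\|\nabla f\|_p\,\|\mathcal A(t\nabla z)\|_{p'} .$$
By (T3) and the bound for $v$, $\|\widetilde{\mathcal N}_1(\nabla u)\|_p\lesssim\|\nabla f\|_p$. The interior reverse Hölder inequality for $\nabla u$ lets us replace $\widetilde{\mathcal N}_1$ by $\widetilde{\mathcal N}_2$. This proves Theorem 5. ∎

## 4. Proof of Theorem 1

The hypotheses are invariant under transposition. By Theorem 5 and (T3), it suffices to show that $h_Q(A)^2$ is Carleson. Fix a dyadic cube $R$. No constant below depends on $R$.

### 4.1 Holomorphic correctors

Let $\mathcal O_\lambda$ be the set of complex $(n+1)\times(n+1)$ matrices $B\in L^\infty(\mathbb R^n)$ with $\operatorname{Re}B\xi\cdot\bar\xi\ge\lambda|\xi|^2$ and $|B|\le\lambda^{-1}$. We regard functions of $x$ as $t$-independent functions on $\Omega$.

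For $B\in\mathcal O_\lambda$, $e=e_j$ and $s>0$, the Lax–Milgram lemma defines $w,z_{il}\in H^1(\mathbb R^n)$, for $i\le n$ and $l\le n+1$, by
$$F=B(1_{5R}\,e+\nabla w),\qquad s^{-2}w=\sum_{i\le n}\partial_iF_i,\qquad(s^{-2}-\Delta)z_{il}=\partial_iF_l .\tag{9}$$
Let $\Phi(B)(x,s)$ be the list of all the functions $s^{-1}w(x)$ and $s^{-1}z_{il}(x)$, for all $j$. For dyadic $T\subset R$, put $\mathcal H_T=L^2(5T\times(0,\ell(T)),\,dx\,ds/s)$.

**Lemma 7.** *The map $\Phi$, with values in $\mathcal H_T$, is holomorphic near $\mathcal O_\lambda$. For all $r\ge0$ and $B\in\mathcal O_\lambda$,*
$$\|D^r\Phi(B)\|\le C(r,n,\lambda)\,|T|^{1/2}.$$

*Proof.* Let $B\in\mathcal O_{\lambda/2}$. For a constant $c>0$, the vector $Z=(w,cz)$ solves $(s^{-2}+\mathcal L)Z=\operatorname{div}\mathbf f$. Here $\mathbf f$ is independent of $s$, $|\mathbf f|\lesssim1_{5R}$, and $\mathcal L$ is the triangular system with form
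$$\int B\nabla Z^0\cdot\overline{\nabla\phi^0}+\sum_{i,l}\int\Big(\nabla Z^{il}\cdot\overline{\nabla\phi^{il}}+c\,(B\nabla Z^0)_l\,\overline{\partial_i\phi^{il}}\Big).$$
For small $c=c(n,\lambda)$ this system is pointwise uniformly accretive. Moreover $Z/s=\theta_s\mathbf f$.

Apply the Kato estimate in (T1) to $1_{10T}\mathbf f$. For the rest of $\mathbf f$, the off-diagonal estimate on dyadic annuli gives an $L^2(5T)$ bound $C(s/\ell(T))|T|^{1/2}$ when $s<\ell(T)$. Thus $\|\Phi(B)\|_{\mathcal H_T}\lesssim|T|^{1/2}$ on $\mathcal O_{\lambda/2}$. This set contains the $\lambda/2$-neighbourhood of $\mathcal O_\lambda$.

For fixed $s$, the solution of (9) is holomorphic in $B$, by the Neumann series. Hence the pairing of $\Phi(B)$ with any compactly supported test function is holomorphic. Together with the uniform bound, this makes $\Phi$ holomorphic into $\mathcal H_T$. Cauchy's inequalities finish the proof. ∎

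**Lemma 8.** *If $B\in\mathcal O_\lambda$ is real and $Q\subset R$, then*
$$h_Q(A)^2\lesssim\|A-B\|^2_{L^\infty(U_Q)}+\frac1{|Q|}\int_{\ell(Q)/2}^{\ell(Q)}\int_{5Q}|\Phi(B)|^2\,\frac{dx\,ds}s .$$

*Proof.* Fix $s\in(\ell(Q)/2,\ell(Q))$ and let $\kappa=\|\Phi(B)(\cdot,s)\|_{5Q}$. Put $M=(1-s^2\Delta)^{-1}$. By (9),
$$z_{il}=s^2\partial_iMF_l,\qquad\sum_{i\le n}z_{ii}=Mw,\qquad F_l=MF_l-\sum_{i\le n}\partial_iz_{il}.$$
Set $z_{n+1,l}=0$ and $\sigma_{li}=z_{li}-z_{il}$. These identities give
$$F=MF+\operatorname{div}\sigma-\nabla Mw .$$

Let $\bar a$ be the mean of $MF$ on $3Q$. Poincaré's inequality and the first identity give $\|MF-\bar a\|_{3Q}\lesssim\kappa$. Caccioppoli's inequality for $(1-s^2\Delta)Mw=w$ and the second identity give $\|\nabla Mw\|_{3Q}\lesssim\kappa$. Caccioppoli's inequality for $w$ gives $\|\nabla w\|_{3Q}\lesssim1+\kappa$.

Therefore (1) holds with
$$E=MF-\bar a-\nabla Mw+(A-B)(e+\nabla w),$$
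at cost $\lesssim\kappa+\|A-B\|_{L^\infty(U_Q)}$. Square and average over $s$. ∎

### 4.2 The DKP parameter

After rescaling, assume $|b|\le1$. Let $\mathbb D\subset\mathbb R^k$ be a ball containing the closure of the range of $P$. Consider the compact set of $(y,p)$ with $|y|\le1$ and $p\in\overline{\mathbb D}$ at which $\Psi$ is $\lambda$-elliptic. Take a compactly supported cutoff $0\le\chi\le1$ that equals one on this set and is supported where $\Psi$ is $\lambda/2$-elliptic.

Replace $\Psi$ by $\chi\Psi+(1-\chi)I$, and $\lambda$ by $\lambda/2$. This does not change $A$. Now $\Psi$ is $\lambda$-elliptic everywhere and all its derivatives are bounded.

For $\beta\in L^\infty(\mathbb R^n;\mathbb R^d)$, let $\Xi(\beta)$ be the function $(p,x,s)\mapsto\Phi(\Psi(\beta,p))(x,s)$. Define the seminorms
$$[\Xi]_Q^2=\sum_{|\alpha|\le k}\int_{\mathbb D}\int_{\ell(Q)/2}^{\ell(Q)}\int_{5Q}|\partial_p^\alpha\Xi|^2\,\frac{dx\,ds}s\,dp .$$
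The map $(\beta,p)\mapsto\Psi(\beta,p)\in L^\infty$ is smooth with bounded derivatives. The sets $5Q\times(\ell(Q)/2,\ell(Q))$ have bounded overlap. So Lemma 7 and the chain rule give, for every dyadic $T\subset R$,
$$\sum_{Q\subset T}[\Xi(\beta)]_Q^2\lesssim|T|,\qquad\sum_{Q\subset T}[\Xi(\beta)-\Xi(\beta')]_Q^2\lesssim\|\beta-\beta'\|_\infty^2\,|T| .\tag{10}$$

Apply Lemma 8 with $B=\Psi(\beta,p_Q)$, where $p_Q$ is the mean of $P$ on $U_Q$. The Hilbert-valued Sobolev embedding $H^k(\mathbb D)\subset C(\overline{\mathbb D})$ gives, for every $\beta$,
$$h_Q(A)^2|Q|\lesssim\Big(\|b-\beta\|^2_{L^\infty(U_Q)}+(\operatorname{osc}_{U_Q}P)^2\Big)|Q|+[\Xi(\beta)]_Q^2 .\tag{11}$$

### 4.3 Telescoping over the jumps

For $m\ge1$ choose a $2^{-m}$-cut $\mathcal F_m$ with $\sum_{\mathcal F_m}|Q|\le(N_b(2^{-m})+1)|R|$. Put $\mathcal G_0=\emptyset$ and
$$\mathcal G_m=\mathcal F_1\cup\dots\cup\mathcal F_m\cup\{Q\subset R:\ell(Q)>2^{-m}\ell(R)\}.$$
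For $m\ge1$, $\mathcal G_m$ is a $2^{-m}$-cut containing $R$. It satisfies $\sum_{\mathcal G_m}|Q|\le M_m|R|$, where $M_m=\sum_{i\le m}(N_b(2^{-i})+2)$. Since $N_b$ is nonincreasing, (J) gives
$$\Sigma:=\sum_{m\ge1}2^{-m}\sqrt{M_m}\le2\sum_{i\ge1}2^{-i}\sqrt{N_b(2^{-i})+2}<\infty .$$

For $Q\subset R$, let $m(Q)$ be the largest $m\ge0$ with $Q\notin\mathcal G_m$. For $1\le m\le m(Q)$, let $T_m(Q)$ be the largest cube $T\supset Q$ in $R$ such that the chain from $Q$ to $T$ avoids $\mathcal G_m$. Each such $T$ is a child of a member of $\mathcal G_m$. So for fixed $m$, the measures of the distinct cubes $T_m(Q)$ sum to at most $M_m|R|$.

Put $\beta_{0,Q}=0$. For $1\le m\le m(Q)$ and $T=T_m(Q)$, define
$$\beta_{m,Q}=b(\cdot,\ell(T))\ \text{ on }3T,\qquad\beta_{m,Q}=\beta_{m-1,Q}\ \text{ elsewhere}.$$
For $1\le i\le m$ we have $T_i(Q)=T_i(T)\supset T$. So the pair $(\beta_{m,Q},\beta_{m-1,Q})$ depends only on $m$ and $T$. The definition of a cut and $|b|\le1$ give
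$$\|\beta_{m,Q}-\beta_{m-1,Q}\|_\infty\le2^{1-m},\qquad\|b-\beta_{m,Q}\|_{L^\infty(U_Q)}\le2^{-m}.$$
The second bound also holds for $m=0$.

Use (11) with $\beta=\beta_{m(Q),Q}$ and sum over $Q\subset R$. The oscillation terms sum to $O(|R|)$ because $P$ is DKP. Since $Q\in\mathcal G_{m(Q)+1}$,
$$\sum_{Q\subset R}4^{-m(Q)}|Q|\le\sum_{m\ge0}4^{-m}M_{m+1}|R|\le4\Sigma^2|R| .$$
For the last term, telescope in $m$ and use Minkowski's inequality and (10):
$$\begin{aligned}\Big(\sum_{Q\subset R}[\Xi(\beta_{m(Q),Q})]_Q^2\Big)^{1/2}&\lesssim|R|^{1/2}+\sum_{m\ge1}\Big(\sum_T\sum_{Q:\,T_m(Q)=T}[\Xi(\beta_{m,Q})-\Xi(\beta_{m-1,Q})]_Q^2\Big)^{1/2}\\&\lesssim|R|^{1/2}+\sum_{m\ge1}\big(4^{-m}M_m|R|\big)^{1/2}=(1+\Sigma)|R|^{1/2}.\end{aligned}$$
Thus $\sum_{Q\subset R}h_Q(A)^2|Q|\lesssim|R|$, which proves Theorem 1. ∎

## 5. Proof of Theorem 3

The construction is in the tradition of the Riesz product examples [MM, FKP]. We build $A$ for $n=1$, together with an exact positive solution $G$. For $n>1$, add an identity block in the other variables and keep the same $G$.

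### Step 1. A martingale on the infinite torus

Put $\nu_m=\nu(2^{-m})$, and let $N_m$ be the power of two in $(\nu_m/2,\nu_m]$. Then $\sum_m2^{-m}\sqrt{N_m}=\infty$. Split the integers $m\ge1$ into consecutive finite blocks $\mathcal M_i$ with
$$D_i:=\sum_{m\in\mathcal M_i}2^{-m}\sqrt{N_m}\ge1 .$$
Split the integers $j\ge1$ into consecutive blocks $\mathcal J_i$ of length $K_i=\max_{m\in\mathcal M_i}N_m$. For $m\in\mathcal M_i$, divide $\mathcal J_i$ into $N_m$ equal intervals, and let $I_m(j)$ be the one containing $j$.

Let $\theta_1,\theta_2,\dots$ be independent and uniform on $\mathbb R/\mathbb Z$. Let $\mathbb E_j$ be the conditional expectation given $\theta_1,\dots,\theta_j$. Put $S_I=|I|^{-1/2}\sum_{l\in I}\cos2\pi\theta_l$ and
$$a_j=1+\delta\sum_{m\in\mathcal M_i}2^{-m}\tanh S_{I_m(j)}\qquad(j\in\mathcal J_i).\tag{12}$$
Then $|a_j-1|\le\delta$. As $j$ runs through $\mathbb N$, the term of level $m$ changes at most $N_m+1$ times.

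Let $d_j=\mathbb E_ja_j-\mathbb E_{j-1}a_j$. Since $\tanh$ is $1$-Lipschitz, $|d_j|\le2\delta D_iK_i^{-1/2}$ for $j\in\mathcal J_i$. Since $\mathbb ES_I^2=1/2$ and $\mathbb ES_I^4\le3/4$, we have $\mathbb E[S_I\tanh S_I]\ge c$ for an absolute $c>0$. By symmetry in the variables of $I_m(j)$,
$$\mathbb E[d_j\cos2\pi\theta_j]=\delta\sum_{m\in\mathcal M_i}2^{-m}|I_m(j)|^{-1/2}\,\mathbb E\big[S_{I_m(j)}\tanh S_{I_m(j)}\big]\ge c\,\delta D_iK_i^{-1/2}.$$

The variables $W_i=\sum_{j\in\mathcal J_i}d_j^2$ are independent. They satisfy $W_i\le4\delta^2D_i^2$ and $\mathbb EW_i\ge c^2\delta^2D_i^2$. So $W_i\ge c^2\delta^2/2$ with probability at least $c^2/8$. By Borel–Cantelli, $\sum_jd_j^2=\infty$ almost surely.

Define a positive martingale by
$$k_0=1,\qquad k_j=k_{j-1}\frac{\mathbb E_ja_j}{\mathbb E_{j-1}a_j}.$$
Almost surely it converges and has square-summable increments [Au]. Since $k_j-k_{j-1}=k_{j-1}d_j/\mathbb E_{j-1}a_j$, its limit is zero. As $\sqrt{k_j}$ is bounded in $L^2$, it follows that $\mathbb E\sqrt{k_j}\to0$.

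If $j$ ends a block and $l>j$, then $k_l/k_j$ is independent of $\theta_1,\dots,\theta_j$. Thus $\mathbb E_j\sqrt{k_l}=\sqrt{k_j}\;\mathbb E\sqrt{k_l}\,/\,\mathbb E\sqrt{k_j}$. For each such $j$ we can therefore fix $j^*>j$ with
$$\sup\,\mathbb E_j\sqrt{k_{j^*}}\le1/j .\tag{13}$$

Finally put $g_j=k_{j-1}/\mathbb E_{j-1}a_j$ and $f_j=a_jg_j$. These are smooth positive functions of finitely many variables, and $g_j$ depends only on $\theta_1,\dots,\theta_{j-1}$. Directly from the definitions,
$$\mathbb E_jf_j=k_j=\mathbb E_jf_{j+1},\qquad\tfrac12\le g_{j+1}/g_j\le2,\qquad g_{j+1}\le2k_j.\tag{14}$$

### Step 2. Choice of scales

For integers $1\le\Lambda_1<\Lambda_2<\cdots$, write $F^\sharp(x)=F(\Lambda_1x,\Lambda_2x,\dots)$. If $F$ is a smooth function of finitely many variables and $\mathbb E_jF=0$, where $j\ge1$, then
$$\sup_{0\le x\le1}\Big|\int_0^xF^\sharp\Big|\le C_F\sup_{l>j}\frac{\Lambda_{l-1}}{\Lambda_l}.\tag{15}$$
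Indeed, $F$ is a finite sum over $l>j$ of terms $\mathbb E_lF-\mathbb E_{l-1}F=\partial_lU$, with $U$ smooth and periodic in $\theta_1,\dots,\theta_l$. For each term,
$$(\partial_lU)^\sharp=\Lambda_l^{-1}(U^\sharp)'-\sum_{i<l}(\Lambda_i/\Lambda_l)(\partial_iU)^\sharp .$$

Fix numbers $0<\varepsilon_j\le1/2$ with $\varepsilon_{j+1}\le\varepsilon_j/2$, as small as Step 3 requires. Choose $\Lambda_1,t_1,\Lambda_2,t_2,\dots$ in this order. With $s_0=1$ and $s_j=e^{-2^j}t_j$, we require
$$t_j\big(1+\|g_j^\sharp\|_{C^j}+\|g_{j+1}^\sharp\|_{C^j}\big)\le\varepsilon_js_{j-1},\tag{16}$$
$$\sup_{0\le x\le1}\Big|\int_0^x(f_{j+1}-f_j)^\sharp\Big|\le\varepsilon_jt_j,\tag{17}$$
$$\int_0^1\sqrt{k^\sharp_{j^*}}\,dx\le2/j\quad\text{whenever $j$ ends a block.}\tag{18}$$

This is possible. The norms in (16) involve only $\Lambda_1,\dots,\Lambda_j$. By (13)–(15), conditions (17) and (18) only require the ratios $\Lambda_{l-1}/\Lambda_l$ with $l>j$ to be small. So each $\Lambda_l$ faces finitely many constraints, all known when it is chosen.

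### Step 3. The operator

Let $\phi$ be smooth and nonincreasing, with $\phi=1$ on $(-\infty,-1]$ and $\phi=0$ on $[0,\infty)$. Put $\phi_j(t)=\phi(2^{-j}\log(t/t_j))$. It equals $1$ for $t\le s_j$ and $0$ for $t\ge t_j$.

On the strip $\Omega_j=\{t_{j+1}\le t\le t_j\}$ define
$$(f,g)=(1-\phi_j)\,(f_j^\sharp,g_j^\sharp)+\phi_j\,(f_{j+1}^\sharp,g_{j+1}^\sharp).$$
For $t\ge t_1$ put $(f,g)=(f_1^\sharp,g_1^\sharp)$. Let $G(x,t)=\int_0^tg(x,s)\,ds$. By (16), $G$ is smooth and positive, and
$$G(x,t_j)\le2\varepsilon_js_{j-1}.\tag{19}$$
In particular, $G$ vanishes continuously on the boundary.

Put $c_j=\int_0^1(f_{j+1}-f_j)^\sharp$, and let $H_j(x)=\int_0^x\big((f_{j+1}-f_j)^\sharp-c_j\big)$. The function $H_j$ is periodic. By (17), $|c_j|+|H_j|\le3\varepsilon_jt_j$. Define
$$H=-\sum_j\phi_j'H_j,\qquad c(t)=\sum_j(1-\phi_j(t))\,c_j .$$
The field $(H,f+c)$ is divergence free. Set
$$a=\frac fg,\qquad\alpha=\frac{H-G_x}g,\qquad\beta=\frac{c-\alpha G_x}g,\qquad A=\begin{pmatrix}1&\alpha\\\alpha&a+\beta\end{pmatrix}.$$
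Then $A\nabla G=(H,f+c)$, so $LG=0$. Since $g_1$ is constant, $A$ is independent of $t$ for $t\ge t_1$.

On $\Omega_j$, (16) and (17) show that each $X\in\{G_x,H,c\}$ satisfies $|X|+t_j|\partial_tX|\le C_j\varepsilon_j$. Also $g^{-1}+t_j|\partial_tg^{-1}|\le C_j$. Here $C_j$ depends only on $j$, $\phi$ and the torus functions $g_j,g_{j+1}$. It does not depend on the choices in Step 2. So we can fix the $\varepsilon_j$ in advance such that
$$|\alpha|+|\beta|+t_j\big(|\partial_t\alpha|+|\partial_t\beta|\big)\le\delta2^{-j}\quad\text{on }\Omega_j.\tag{20}$$

On $\Omega_j$ we also have, by (14),
$$a=(1-\vartheta)a_j^\sharp+\vartheta a_{j+1}^\sharp,\qquad\vartheta=\phi_jg^\sharp_{j+1}/g\in[0,1],\qquad|\partial_t\vartheta|\le2|\phi_j'| .\tag{21}$$
Thus $|A-I|\le2\delta$.

### Step 4. Verification

*Jumps.* Let $2^{-r-1}<\varepsilon\le2^{-r}$ with $r\ge0$. Define $a^{(r)}$ as in (21), with the same $\vartheta$, but keeping only the levels $m\le r$ in (12). Extend it constantly in $t$ above $t_1$. Then $|a-a^{(r)}|\le\delta2^{-r}$. The $1$-variation of $a^{(r)}$ is at most
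$$4\delta\sum_{m\le r}2^{-m}(N_m+1)\lesssim2^{-r}\nu_r ,$$
because $\nu_{m+1}\ge2^\gamma\nu_m$ with $\gamma>1$.

Let $A^{(r)}$ be $A$ with $a$ replaced by $a^{(r)}$. By (20) and $2^{-r}\nu_r\ge1$, its $1$-variation is also $\lesssim2^{-r}\nu_r$. A jump of $A$ larger than $\varepsilon$ forces a jump of $A^{(r)}$ of size at least $2^{-r-2}$. Hence $J_A(\varepsilon)\lesssim\nu_r\le\nu(\varepsilon)$. Lemma 4(b) now gives assertion 1.

*The conditions $(C_q)$.* By (20) and (21),
$$t\|\partial_tA(\cdot,t)\|_\infty\lesssim\sum_j2^{-j}\Big(1_{[s_j,t_j]}(t)+\frac t{t_j}1_{(0,t_j]}(t)\Big).$$
Take the supremum over heights in $(t/2,2t)$. The $j$-th term then has $L^q(dt/t)$ norm $\lesssim2^{-j}2^{j/q}$. This is summable for every $q>1$, which gives assertion 2.

*Singularity.* For $t_{l+1}\le t\le s_l$ we have $g=g_{l+1}^\sharp$. By (14) and (19),
$$G(x,s_l)/s_l\le2k_l^\sharp(x)+2\varepsilon_{l+1}.$$
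By (18), Fatou's lemma and periodicity, $\liminf_{t\to0}G(x,t)/t=0$ for almost every $x$.

Let $\omega$ be the elliptic measure with a fixed pole. The Green function estimate and the boundary comparison principle of [CFMS] give $\omega(B(x,t))\approx t^{n-1}G(x,t)$ for small $t$, locally uniformly in $x$. So the absolutely continuous part of $\omega$ has density zero almost everywhere. This proves assertion 3. ∎
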